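\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[left=2cm,right=2cm,top=1.5cm,bottom=1.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathop{\mathbb E}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\wco}{\omega^{\mathrm{co}}}

\begin{document}

\title{On the parallel repetition of entangled XOR games with any number of players}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the commuting-operator value of a $k$-player XOR game, if it is less than one, decays exponentially under parallel repetition. The number of players and the distribution of the questions are arbitrary, and the result holds for linear games over any finite abelian group. We also determine the limit of the value under XOR repetition. The upper bounds apply to players who share a finite-dimensional entangled state, for whom exponential decay in all XOR games was known with two and three players. When the questions are pairwise connected, it is enough to assume that the finite-dimensional value is less than one. As applications we obtain a direct product theorem for entanglement-assisted communication and a dichotomy for the classical bias under XOR repetition.
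\end{abstract}

\section{Introduction}

In 1998 Raz published the Parallel Repetition Theorem \cite{raz}: if two players cannot win a game with certainty, then their probability of winning $n$ simultaneous copies of it is exponentially small in $n$.\footnote{In a game, a referee draws a tuple of questions from a known distribution and hands one question to each player. The players answer without communicating, and a known predicate decides whether they win. The value is the supremum of the winning probability.} The difficulty is that each answer may depend on all $n$ questions that the player receives.

Two extensions took much longer. The first allows more players. For many years the only general bound was that of Verbitsky \cite{verb}, which comes from the density Hales--Jewett theorem. Exponential decay was obtained only recently; see \cite{expo}. The second allows the two players to share entanglement. Here exponential decay was shown for XOR games \cite{csuu}, for projection games \cite{dsv}, and recently for all games \cite{openai}. Much less is known when the two extensions are combined, apart from special question distributions such as product distributions \cite{cwy}.

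\subsection{Repetition of XOR games}

In an XOR game each player answers with a bit, and only the parity of the answers matters. The \emph{bias} is twice the value minus one. Cleve, Slofstra, Unger and Upadhyay \cite{csuu} showed that the entangled bias of two-player XOR games is multiplicative. Their proof rests on a semidefinite description of the bias that is special to two players.

Braverman and Minzer \cite{bm} proved exponential decay of the \emph{classical} value for XOR games with any number of players, also over finite abelian groups. For \emph{entangled} players, exponential decay was established in \cite{three} for three-player XOR games (Theorem~\ref{t.three} below), where it is also shown that the bias is not multiplicative. To our knowledge, the problem has remained open for four or more players.

Perfect play is better understood. Watts, Harrow, Kanwar and Natarajan \cite{whkn} showed that an XOR game has commuting-operator value one if and only if it has no \emph{refutation}, which is a word in the questions with certain cancellation properties. Watts and Helton \cite{wh} showed that, with three players, such a game has a perfect finite-dimensional strategy.

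\paragraph{Previous Cauchy--Schwarz arguments.}
The method of \cite{bm} is to glue two copies of a game along some of its players. The glued players disappear, each of the others is replaced by two new players, and the Cauchy--Schwarz inequality compares the two games. A refutation prescribes a sequence of gluings after which no player is left. Costa \cite{costa} used this method in a counting problem in product spaces.

With entanglement, the usual Cauchy--Schwarz step produces two operators that act on the same register. The two copies of a player must then be treated as one. This suffices for product distributions \cite{bbbll}, but the argument of \cite{bm} needs to glue the two copies at different times.

\subsection{Main notions and results}

We show that the gluing step can be carried out for entangled players in such a way that the two copies remain separate players (Proposition~\ref{p.double}). Combined with the combinatorial argument of \cite{bm}, this gives a general decay estimate, Theorem~\ref{t.system}. From it we deduce our main result, Theorem~\ref{t.main}.

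\subsubsection{Systems and refutations}

\paragraph{Systems.}
A \emph{system} $\cS=(E,\mu,c,(x_i)_{i\in I})$ consists of a finite set $E$, a probability measure $\mu$ that is positive on $E$, a function $c$ from $E$ to the unit circle, and maps $x_i:E\to X_i$ indexed by a finite set $I$ of \emph{players}. The set $I$ may be empty. The \emph{bias} of $\cS$ is
\[
\beta(\cS)=\sup\Big|\Ex_{e\sim\mu}c(e)\Big\langle\psi,\prod_{i\in I}T_i(x_i(e))\,\psi\Big\rangle\Big|.
\]
The supremum runs over Hilbert spaces $\cH$, unit vectors $\psi\in\cH$, pairwise commuting von Neumann algebras $\cA_i$ on $\cH$, and contractions $T_i(x)\in\cA_i$ for $x\in X_i$.\footnote{Inner products are linear in the second variable. A contraction is an operator of norm at most one.} If $I=\emptyset$, then $\beta(\cS)=|\Ex c|$.

The \emph{power} $\cS^n$ has the set $E^n$, the measure $\mu^n$, the function $(e_1,\ldots,e_n)\mapsto\prod_s c(e_s)$, and the same players, with the maps $x_i$ applied coordinatewise.

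\paragraph{Refutations.}
Write $F(Y)$ for the free group on a set $Y$. A \emph{refutation} of $\cS$ of length $L$ is a list $(e_\ell,\varepsilon_\ell)_{\ell=1}^L$ in $E\times\{1,-1\}$ such that
\begin{equation}\label{e.ref}
\sum_{\ell=1}^L\varepsilon_\ell=0,\qquad
\prod_{\ell=1}^L x_i(e_\ell)^{\varepsilon_\ell}=1\ \text{ in }F(X_i)\text{ for all }i\in I,\qquad
\prod_{\ell=1}^L c(e_\ell)^{\varepsilon_\ell}\neq1 .
\end{equation}

\subsubsection{Exponential decay for refutable systems}

\begin{theorem}[Decay for refutable systems]\label{t.system}
Let $\cS$ be a system in which $c$ takes values in the $m$-th roots of unity, $m\geq 2$, and let $p=\min_{e}\mu(e)$. If $\cS$ has a refutation of length $L$, then for every $n\geq1$
\[
\beta(\cS^n)\leq\theta^n,\qquad\text{where }\ \theta=\Big(1-\frac{4p^{R}}{m^2}\Big)^{1/R}<1\ \text{ and }\ R=2^{2^L}.
\]
\end{theorem}

\subsubsection{Repetition theorem for linear games}

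Let $G$ be a finite abelian group and let $k\geq2$. A \emph{linear game} $\cG=(E,\mu,t)$ over $G$ consists of a finite set $E\subset X_1\times\cdots\times X_k$, a probability measure $\mu$ that is positive on $E$, and a target $t:E\to G$. We assume that the projections $x_i:E\to X_i$ are onto. The referee draws $e\sim\mu$, and player $i$ receives $x_i(e)$ and answers $a_i\in G$. The players win if $a_1+\cdots+a_k=t(e)$. XOR games are the case $G=\Z_2$.

A \emph{commuting-operator strategy} consists of $\cH$, $\psi$ and $\cA_1,\ldots,\cA_k$ as above, together with positive operators $P_i^a(x)\in\cA_i$ satisfying $\sum_aP_i^a(x)=1$. The answers $(a_i)$ are given with probability $\langle\psi,\prod_iP_i^{a_i}(x_i(e))\psi\rangle$. The supremum of the winning probability is denoted by $\wco$. The \emph{entangled value} $\omega^*$ is the supremum over finite-dimensional spaces $\cH=\bigotimes_i\cH_i$ with $\cA_i$ acting on $\cH_i$. Thus $\omega^*\leq\wco$.

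We consider two repetitions, each with $n$ independent questions $e_1,\ldots,e_n$. In the \emph{parallel repetition} $\cG^n$ each player gives $n$ answers, and all $n$ copies must be won. The \emph{sum repetition} $\cG^{\oplus n}$ is the linear game with target $t(e_1)+\cdots+t(e_n)$. For $G=\Z_2$ this is the XOR repetition.

The maps $x_i$ and $t$ extend to homomorphisms $x_i:F(E)\to F(X_i)$ and $t:F(E)\to G$. We define the subgroup
\[
B=B(\cG)=t\Big(\bigcap_{i=1}^k\ker x_i\Big)\leq G .
\]

\begin{theorem}[Repetition theorem for linear games]\label{t.main}
Let $\cG$ be a linear game with any number of players. Then $\wco(\cG)<1$ if and only if $B\neq\{0\}$. In that case there is $\theta=\theta(\cG)\in(0,1)$ such that, for every $n\geq1$,
\begin{enumerate}[(i)]
\item $\displaystyle \omega^*(\cG^n)\leq\wco(\cG^n)\leq\Big(1-\frac{1-\theta}{|G|}\Big)^n$;
\item $\displaystyle \frac1{|B|}\leq\wco(\cG^{\oplus n})\leq\frac1{|B|}+\theta^n$.
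\end{enumerate}
\end{theorem}

For $G=\Z_2$, the equivalence in Theorem~\ref{t.main} is the criterion of \cite{whkn}. The closest earlier result on repetition is the following.

\begin{theorem}[Three-player XOR games, \cite{three}]\label{t.three}
If $\cG$ is a three-player XOR game with $\omega^*(\cG)<1$, then the entangled bias of $\cG^{\oplus n}$ decays exponentially in $n$.
\end{theorem}

By \cite{wh}, the conditions $\omega^*(\cG)<1$ and $\wco(\cG)<1$ are equivalent for these games. So Theorem~\ref{t.main} contains Theorem~\ref{t.three}, and it goes further in three directions.
\begin{itemize}
\item The number of players is arbitrary.
\item The bounds hold for commuting-operator strategies.
\item The group is arbitrary, and part (ii) identifies the limit of the value.
\end{itemize}

\subsubsection{Finite-dimensional strategies}

For general games $\omega^*$ and $\wco$ can differ \cite{mip}, so it is of interest to weaken the hypothesis of Theorem~\ref{t.main} to $\omega^*(\cG)<1$. Fix $e_0\in E$.

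\begin{definition}[group model]\label{d.model}
A \emph{group model} of $\cG$ consists of groups $K_1,\ldots,K_k$, maps $g_i:X_i\to K_i$, a subgroup $H\leq K_1\times\cdots\times K_k$ and a homomorphism $\sigma:H\to G$ with the following property. For every $e\in E$, the element $g(e)=(g_i(x_i(e)))_{i=1}^k$ belongs to $H$ and $\sigma(g(e))=t(e)-t(e_0)$. The model is \emph{finite} if all the $K_i$ are finite.
\end{definition}

The questions of $\cG$ are \emph{pairwise connected} if, for all $i\neq j$, the bipartite graph on $X_i\sqcup X_j$ with edges $(x_i(e),x_j(e))$, $e\in E$, is connected.

\begin{theorem}[Pairwise connected questions]\label{t.conn}
Let $\cG$ be a linear game with pairwise connected questions. If $B=\{0\}$, then $\cG$ has a finite group model and a perfect finite-dimensional strategy. Consequently, (i) and (ii) of Theorem~\ref{t.main} hold whenever $\omega^*(\cG)<1$.
\end{theorem}

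We do not prove that $\omega^*(\cG)<1$ implies $\wco(\cG)<1$ for arbitrary sets of questions; see Section~\ref{s.final}.

\subsection{Applications}

\paragraph{Communication.}
Allow the players to communicate. At each turn one player, determined by the bits sent so far, performs a two-outcome measurement with Kraus operators in his own algebra and broadcasts the outcome. At the end the players answer as before.\footnote{In the finite-dimensional model this also covers quantum communication, since a qubit can be teleported with two classical bits.}

\begin{corollary}\label{c.comm}
Let $\cG$ be a linear game with $\wco(\cG)<1$. There is $\eta>0$ such that the following holds for every $n$. Commuting-operator players who broadcast at most $\eta n$ bits win at least $(1-\eta)n$ of the copies in $\cG^n$ with probability at most $2^{-\eta n}$. They win $\cG^{\oplus n}$ with probability at most $1/|B|+2^{-\eta n}$.
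\end{corollary}

\begin{proof}
There are at most $2^{\eta n}$ transcripts. Fix one, and let $V_i\in\cA_i$ be the ordered product of the Kraus operators that player $i$ applies along it. The probability of this transcript together with the answers $(a_i)$ is $\langle\psi,\prod_iV_i^*P_i^{a_i}V_i\,\psi\rangle$, and $\sum_aV_i^*P_i^aV_i\leq1$. Hence Proposition~\ref{p.upper} below applies to each transcript.

Put $\vartheta=1-(1-\theta)/|G|$ and $r=\lfloor\eta n\rfloor$. To bound the probability of winning a given set of $n-r$ copies, fix the other questions and sum over the other answers. The first probability is then at most $2^{\eta n}\binom nr\vartheta^{n-r}$.

For the second, expand the winning condition in the characters of $G$. The $|G|/|B|$ characters that are trivial on $B$ contribute at most $1/|B|$, and the others contribute at most $2^{\eta n}\theta^n$. Both estimates give the claim when $\eta$ is small.
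\end{proof}

\paragraph{The classical XOR lemma.}
For pairwise connected questions, the behaviour of classical players under XOR repetition is decided by the entangled value of a single copy.

\begin{corollary}\label{c.class}
Let $\cG$ be an XOR game with pairwise connected questions. If $\omega^*(\cG)<1$, then the classical, entangled and commuting-operator biases of $\cG^{\oplus n}$ decay exponentially. If $\omega^*(\cG)=1$, then the classical bias of $\cG^{\oplus n}$ is bounded below by a positive constant independent of $n$.
\end{corollary}

\begin{proof}
The first assertion follows from Theorem~\ref{t.conn}. In the second case $B=\{0\}$ by Theorem~\ref{t.main}, so $\cG$ has a finite group model. Put $h=g(e_1)\cdots g(e_n)\in H$. Player $i$ can compute the coordinate $h_i$, and the target equals $\sigma(h)+nt(e_0)$.

Let $h^*$ be a most likely value of $h$. Player $i$ answers with an independent uniform bit if $h_i\neq h_i^*$. Otherwise he answers $0$, except that player $1$ answers $\sigma(h^*)+nt(e_0)$. This strategy has bias $\Pr(h=h^*)\geq1/|H|$.
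\end{proof}

\subsection{Outline of the paper}

Section~\ref{s.double} defines the double of a system and proves the inequality that compares their biases. In Section~\ref{s.system} we follow a refutation through repeated doubling and obtain Theorem~\ref{t.system}. The combinatorial argument in that section is due to Braverman and Minzer \cite[Lemmas~3.1 and~3.3]{bm}, and we include it in the form given by Costa \cite[proof of Proposition~3.2]{costa}. Theorem~\ref{t.main} is proved in Section~\ref{s.main} and Theorem~\ref{t.conn} in Section~\ref{s.conn}.

\section{Doubling a system}\label{s.double}

\subsection{The double}

\begin{definition}[double of a system]\label{d.double}
Let $\cS=(E,\mu,c,(x_i)_{i\in I})$ be a system and let $\emptyset\neq K\subset I$. Write $x_K=(x_i)_{i\in K}$ and let $\mu_K$ be the law of $x_K(e)$. The \emph{double} $D_K\cS$ is the system with
\[
E'=\{(e,e')\in E^2: x_K(e)=x_K(e')\},\qquad
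\mu'(e,e')=\frac{\mu(e)\mu(e')}{\mu_K(x_K(e))},\qquad
c'(e,e')=c(e)\overline{c(e')}.
\]
Its set of players is $(I\setminus K)\times\{0,1\}$, and the maps are $x_{(i,0)}(e,e')=x_i(e)$ and $x_{(i,1)}(e,e')=x_i(e')$.
\end{definition}

Under $\mu'$, the elements $e$ and $e'$ are conditionally independent given $x_K$. The following facts are immediate from the definition.

\begin{observation}\label{o.double}
The systems $D_K(\cS^n)$ and $(D_K\cS)^n$ coincide under the natural identification of their sets. Moreover $\min\mu'\geq(\min\mu)^2$, and if $c$ takes values in the $m$-th roots of unity, then so does $c'$.
\end{observation}

\subsection{A Cauchy--Schwarz inequality for commuting algebras}

We use the standard form of a von Neumann algebra. A prime denotes the commutant.

\begin{theorem}[Standard form, Haagerup \cite{haag}]\label{t.haag}
Every von Neumann algebra $\cN$ has a faithful normal unital representation $\pi$ on a Hilbert space $\mathcal K$, with an antilinear isometric involution $J$ of $\mathcal K$ and a self-dual cone $\mathcal P\subset\mathcal K$, such that the following hold.
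\begin{enumerate}[(a)]
\item $J\pi(\cN)J=\pi(\cN)'$.
\item $\pi(M)J\pi(M)J\,\mathcal P\subset\mathcal P$ for every $M\in\cN$.
\item Every normal state of $\cN$ has the form $M\mapsto\langle\xi,\pi(M)\xi\rangle$ for a unit vector $\xi\in\mathcal P$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{l.cs}
Let $\cN$ be a von Neumann algebra on $\cH$ and let $\psi\in\cH$ be a unit vector. Take $\pi$, $J$, $\mathcal P$ from Theorem~\ref{t.haag}, and let $\xi\in\mathcal P$ represent the state $M\mapsto\langle\psi,M\psi\rangle$. Then, for every $M\in\cN$ and every contraction $U\in\cN'$,
\[
|\langle\psi,MU\psi\rangle|^2\leq\langle\xi,\pi(M)J\pi(M)J\xi\rangle .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l.cs}]
For $M,N\in\cN$ put $Q(M,N)=\langle\xi,\pi(M)J\pi(N)J\xi\rangle$. This form is linear in $M$ and antilinear in $N$. By (b) and the self-duality of $\mathcal P$, we have $Q(M,M)\geq0$ for all $M$. Hence $Q$ satisfies the Cauchy--Schwarz inequality.

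Since $\psi$ and $\xi$ induce the same state, the rule $V(M\psi)=\pi(M)\xi$ defines an isometry on the closure of $\cN\psi$. Extend $V$ by zero on the orthogonal complement, which is also invariant under $\cN$. Then $V^*\xi=\psi$ and $VM=\pi(M)V$ for all $M\in\cN$. Taking adjoints gives $MV^*=V^*\pi(M)$.

It follows that the contraction $VUV^*$ commutes with $\pi(\cN)$. By (a), we have $VUV^*=J\pi(N)J$ for some contraction $N\in\cN$. Therefore
\[
Q(M,N)=\langle\xi,\pi(M)VUV^*\xi\rangle=\langle V^*\xi,MU\psi\rangle=\langle\psi,MU\psi\rangle .
\]
Finally, $|Q(M,N)|^2\leq Q(M,M)\,Q(N,N)\leq Q(M,M)$.
\end{proof}

\paragraph{Comment.}
If $\cN$ is a full matrix algebra and the state has density matrix $\rho$, then $\mathcal K$ is the space of matrices, $J$ is the adjoint, and $\xi=\rho^{1/2}$. In this case $Q(M,N)=\operatorname{Tr}(\rho^{1/2}M\rho^{1/2}N^*)$. This form is familiar from the study of two-player games, for instance in \cite{dsv}. What matters here is that one copy of $M$ acts from the left and the other from the right, so that the two copies commute.

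\subsection{Doubling and the bias}

\begin{proposition}[Doubling inequality]\label{p.double}
For every system $\cS$ and every $\emptyset\neq K\subset I$, we have $\beta(\cS)^2\leq\beta(D_K\cS)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p.double}]
Fix $\psi$, $\cA_i$ and $T_i(x)$ as in the definition of $\beta(\cS)$. Let $\cN$ be the von Neumann algebra generated by the $\cA_i$ with $i\notin K$; it consists of the scalars if $K=I$. For $b=(b_i)_{i\in K}$ in the range of $x_K$, put
\[
U_b=\prod_{i\in K}T_i(b_i)\in\cN',\qquad
M_b=\Ex\Big[c(e)\prod_{i\notin K}T_i(x_i(e))\ \Big|\ x_K(e)=b\Big]\in\cN .
\]
Each $U_b$ is a contraction. By Jensen's inequality and Lemma~\ref{l.cs},
\begin{align*}
\Big|\Ex_{e\sim\mu}c(e)\Big\langle\psi,\prod_{i\in I}T_i(x_i(e))\psi\Big\rangle\Big|^2
&\leq\Ex_{b\sim\mu_K}|\langle\psi,M_bU_b\psi\rangle|^2
\leq\Ex_{b\sim\mu_K}\langle\xi,\pi(M_b)J\pi(M_b)J\xi\rangle\\
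&=\Ex_{(e,e')\sim\mu'}c(e)\overline{c(e')}\Big\langle\xi,\prod_{i\notin K}\pi\big(T_i(x_i(e))\big)\prod_{i\notin K}J\pi\big(T_i(x_i(e'))\big)J\,\xi\Big\rangle .
\end{align*}
The vector $\xi$ does not depend on $b$, and the conjugate appears because $J$ is antilinear.

Give the algebra $\pi(\cA_i)$ to player $(i,0)$ and the algebra $J\pi(\cA_i)J$ to player $(i,1)$. These algebras commute pairwise, by the commutation of the $\cA_i$ and by Theorem~\ref{t.haag}(a). The operators $\pi(T_i(x))$ and $J\pi(T_i(x))J$ are contractions in them. So the last expression is at most $\beta(D_K\cS)$.
\end{proof}

\section{Proof of Theorem~\ref{t.system}: removing the players}\label{s.system}

\paragraph{Heights.}
Let $y_1^{\varepsilon_1}\cdots y_L^{\varepsilon_L}$ be a word that is trivial in a free group. Its \emph{height sequence} is $h=(h(1),\ldots,h(L))$, where $h(\ell)$ is the length of the reduced form of the first $\ell$ letters. We put $h(0)=0$. The sequence moves by $\pm1$ at each step and ends at $0$, so there are at most $2^L$ height sequences of length $L$. We order them lexicographically.

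Reduce the word from left to right. If $h$ falls at $\ell$, then the letter in position $\ell$ cancels the last surviving letter, and we write $\tau(\ell)$ for the position of that letter. If $h$ rises at $\ell$, we put $\tau(\ell)=\ell$. We use three properties of $\tau$.
\begin{enumerate}[H1]
\item \label{h1} The position $\tau(\ell)$ is determined by $h(1),\ldots,h(\ell)$.
\item \label{h2} We have $y_{\tau(\ell)}=y_\ell$ for every $\ell$.
\item \label{h3} For any elements $z_1,\ldots,z_L$ of any group, $\prod_{\ell=1}^L z_{\tau(\ell)}^{\varepsilon_\ell}=1$.
\end{enumerate}
The first two hold by construction. For the third, the pairs $\{\tau(\ell),\ell\}$ given by the falls partition the positions and do not cross. The two positions of a pair carry opposite signs, so the product cancels from the innermost pairs outwards.

Given a refutation as in \eqref{e.ref}, let $h_i$ be the height sequence of the word $\prod_\ell x_i(e_\ell)^{\varepsilon_\ell}$. If $I\neq\emptyset$, the \emph{height} of the refutation is $\max_{i\in I}h_i$.

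\begin{lemma}[One step, after \cite{bm,costa}]\label{l.step}
Suppose that $I\neq\emptyset$ and that $\cS$ has a refutation of length $L$ and height $h$. Let $K=\{i\in I:h_i=h\}$. Then $D_K\cS$ has a refutation of length $L$ in which every player has a height sequence smaller than $h$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l.step}]
Let $(e_\ell,\varepsilon_\ell)_{\ell=1}^L$ be the refutation and let $\tau$ be the map associated with $h$. By H\ref{h1} and H\ref{h2}, we have $x_K(e_\ell)=x_K(e_{\tau(\ell)})$ for every $\ell$. Hence
\[
\big((e_\ell,e_{\tau(\ell)}),\,\varepsilon_\ell\big)_{\ell=1}^L
\]
is a list in $E'\times\{1,-1\}$, and its signs still sum to zero. The word of player $(i,0)$ is the word of player $i$, so it is trivial. The word of player $(i,1)$ is trivial by H\ref{h3}. Again by H\ref{h3},
\[
\prod_{\ell}c'(e_\ell,e_{\tau(\ell)})^{\varepsilon_\ell}=\prod_\ell c(e_\ell)^{\varepsilon_\ell}\neq1 .
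\]
So the list is a refutation of $D_K\cS$.

Fix $i\notin K$. Player $(i,0)$ has the height sequence $h_i<h$. For player $(i,1)$, let $\ell$ be the first position at which $h_i$ and $h$ differ. Then $h$ rises and $h_i$ falls at $\ell$, so $\tau(\ell)=\ell$. For $r<\ell$, the sequences $h$ and $h_i$ prescribe the same position $\tau(r)$ by H\ref{h1}, and so $x_i(e_{\tau(r)})=x_i(e_r)$ by H\ref{h2}. Thus the words of $(i,1)$ and $i$ agree in their first $\ell$ letters. The height sequence of $(i,1)$ therefore agrees with $h_i$ up to position $\ell$, and it is smaller than $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.system}]
Start from $\cS_0=\cS$ and apply Lemma~\ref{l.step} as long as there are players, obtaining $\cS_{j+1}=D_{K_j}\cS_j$. The height decreases strictly while players remain. So for some $d\leq2^L$ the system $\cS_d=(E_d,\mu_d,c_d)$ has no players, and it still has a refutation.

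The first and third conditions in \eqref{e.ref} show that $c_d$ is not constant. By Observation~\ref{o.double}, its values are $m$-th roots of unity, and each element of $E_d$ has mass at least $p^{2^d}\geq p^R$. The sum of two distinct $m$-th roots of unity has modulus at most $2\cos(\pi/m)$. Since $1-\cos(\pi/m)\geq2/m^2$, we obtain
\[
|\Ex c_d|\leq1-2p^R\big(1-\cos(\pi/m)\big)\leq1-\frac{4p^R}{m^2}=\theta^R .
\]
Now apply Proposition~\ref{p.double} to the $n$-th powers. By Observation~\ref{o.double}, it gives $\beta(\cS_j^n)^2\leq\beta(\cS_{j+1}^n)$ for each $j<d$. Hence
\[
\beta(\cS^n)^{2^d}\leq\beta(\cS_d^n)=|\Ex c_d|^n\leq\theta^{Rn}.
\]
As $2^d\leq R$, the theorem follows.
\end{proof}

\section{Proof of Theorem~\ref{t.main}: from systems to games}\label{s.main}

\subsection{Upper bounds}

Assume that $B\neq\{0\}$. For a character $\chi$ of $G$, let $\cS_\chi$ be the system $(E,\mu,\overline{\chi\circ t},(x_i)_{i=1}^k)$. If $\chi$ is nontrivial on $B$, then there is a word $w\in\bigcap_i\ker x_i$ with $\chi(t(w))\neq1$. Its exponents sum to zero because $x_1(w)=1$, so $w$ is a refutation of $\cS_\chi$. By Theorem~\ref{t.system}, we may fix $\theta\in(0,1)$ such that
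\begin{equation}\label{e.theta}
\beta(\cS_\chi^n)\leq\theta^n\qquad\text{for all }n\text{ and all }\chi\text{ nontrivial on }B.
\end{equation}

For Corollary~\ref{c.comm} we allow \emph{partial strategies}, in which the condition $\sum_aP_i^a(x)=1$ is relaxed to $\sum_aP_i^a(x)\leq1$. Probabilities and expectations are defined by the same formulas, with total mass at most one.

\begin{proposition}\label{p.upper}
Assume that $B\neq\{0\}$ and let $\theta$ satisfy \eqref{e.theta}.
\begin{enumerate}[(a)]
\item For every partial strategy for $\cG^{\oplus n}$ and every $\chi$ that is nontrivial on $B$, the expectation of $\chi(\sum_ia_i-\sum_st(e_s))$ has modulus at most $\theta^n$.
\item Every partial strategy for $\cG^n$ wins with probability at most $(1-(1-\theta)/|G|)^n$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p.upper}]
If the operators $P^a$ are positive with $\sum_aP^a\leq1$, and $|z_a|\leq1$, then $\sum_az_aP^a$ is a contraction. Indeed, for all vectors $u$ and $v$,
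\[
\Big|\Big\langle u,\sum_az_aP^av\Big\rangle\Big|\leq\sum_a\|(P^a)^{1/2}u\|\,\|(P^a)^{1/2}v\|\leq\|u\|\,\|v\| .
\]
Part (a) follows from \eqref{e.theta} with $T_i(x)=\sum_a\chi(a)P_i^a(x)$.

For (b), let $\boldsymbol\chi=(\chi_1,\ldots,\chi_n)$ be a character of $G^n$, and consider the contractions $T_i^{\boldsymbol\chi}(x)=\sum_{a\in G^n}\boldsymbol\chi(a)P_i^a(x)$. By the orthogonality of characters, the winning probability equals
\[
\frac1{|G|^n}\sum_{\boldsymbol\chi}\ \Ex_{\mathbf e\sim\mu^n}\ \prod_{s=1}^n\overline{\chi_s(t(e_s))}\ \Big\langle\psi,\prod_{i=1}^kT_i^{\boldsymbol\chi}(x_i(\mathbf e))\,\psi\Big\rangle .
\]
Fix a character $\chi^*$ of $G$ that is nontrivial on $B$. Given $\boldsymbol\chi$, let $S=\{s:\chi_s=\chi^*\}$ and condition on the questions $e_s$ with $s\notin S$. Up to a scalar of modulus one, the remaining expectation is one of those in the definition of $\beta(\cS_{\chi^*}^{|S|})$. So its modulus is at most $\theta^{|S|}$, which also holds trivially when $S=\emptyset$. The average of $\theta^{|S|}$ over $\boldsymbol\chi$ is $((|G|-1+\theta)/|G|)^n$.
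\end{proof}

\subsection{Perfect strategies from subgroups}

The next two propositions give a version of the criterion of \cite{whkn} for an arbitrary group $G$.

\begin{proposition}\label{p.model}
A linear game with a group model has a perfect commuting-operator strategy. If the model is finite, then the game has a perfect finite-dimensional strategy.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p.model}]
Write $G$ as a direct sum of cyclic groups. A model of $\cG$ projects to a model for each summand, and perfect strategies for the summands can be played side by side on a tensor product. So we may assume that $G=\Z_m$ with $m\geq2$. Let $\zeta=e^{2\pi\sqrt{-1}/m}$.

There is a unitary representation $U$ of $\prod_iK_i$ with a unit vector $\psi_0$ such that $U(h)\psi_0=\zeta^{\sigma(h)}\psi_0$ for all $h\in H$. In general, take the representation induced from this character of $H$. In the finite case, take the left regular representation on $\bigotimes_i\ell^2(K_i)$ and the vector $\psi_0=|H|^{-1/2}\sum_{h\in H}\zeta^{-\sigma(h)}\delta_h$.

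Let $U_i(x)$ be the image under $U$ of $g_i(x)$, placed in the $i$-th factor, and multiply each $U_1(x)$ by the scalar $\zeta^{t(e_0)}$. The operators of different players generate commuting von Neumann algebras, and
\[
\prod_{i=1}^kU_i(x_i(e))\,\psi_0=\zeta^{t(e)}\psi_0\qquad\text{for all }e\in E .
\]
Give each player an additional register with basis $|0\rangle,\ldots,|m-1\rangle$. Let the following unitary act on that register and on the space of $U$:
\[
W_i(x)=\sum_{r=0}^{m-2}|r+1\rangle\langle r|\otimes U_i(x)+|0\rangle\langle m-1|\otimes U_i(x)^{1-m}.
\]
Then $W_i(x)^m=1$. Put $\psi=m^{-1/2}\sum_r|r,\ldots,r\rangle\otimes\psi_0$. Since $\zeta^{(1-m)t(e)}=\zeta^{t(e)}$, we have $\prod_iW_i(x_i(e))\psi=\zeta^{t(e)}\psi$.

On question $x$, player $i$ measures $W_i(x)$ and answers $a_i$ if the outcome is $\zeta^{a_i}$. Then $\sum_ia_i=t(e)$ with probability one.
\end{proof}

Let $\Gamma$ be the quotient of $F(E)$ by the relation $e_0=1$, and let $\Gamma_i$ be the quotient of $F(X_i)$ by the relation $x_i(e_0)=1$. The maps $x_i$ induce surjections $\phi_i:\Gamma\to\Gamma_i$, whose kernels we denote by $N_i$. Let $\tilde t:\Gamma\to G$ be the homomorphism given by $\tilde t(e)=t(e)-t(e_0)$.

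\begin{proposition}\label{p.free}
If $B=\{0\}$, then $\tilde t$ vanishes on $\bigcap_iN_i$. Hence $\cG$ has a group model in which $K_i=\Gamma_i$, the subgroup $H$ is the image of $(\phi_1,\ldots,\phi_k)$, and $\sigma$ is induced by $\tilde t$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{p.free}]
Define $\iota:\Gamma\to F(E)$ by $e\mapsto ee_0^{-1}$, and define $\iota_i:\Gamma_i\to F(X_i)$ by $x\mapsto x\,x_i(e_0)^{-1}$. Then $x_i\circ\iota=\iota_i\circ\phi_i$ and $t\circ\iota=\tilde t$. If $w\in\bigcap_iN_i$, then $\iota(w)\in\bigcap_i\ker x_i$, and so $\tilde t(w)\in B=\{0\}$. For the model, let $g_i(x)$ be the class of $x$ in $\Gamma_i$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
If $B=\{0\}$, then $\wco(\cG)=1$ by Propositions~\ref{p.free} and~\ref{p.model}. Suppose that $B\neq\{0\}$. Proposition~\ref{p.upper}(b) gives (i), and the case $n=1$ shows that $\wco(\cG)<1$.

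The winning probability in $\cG^{\oplus n}$ is the average, over the characters $\chi$ of $G$, of the expectation of $\chi(\sum_ia_i-\sum_st(e_s))$. A proportion $1/|B|$ of the characters is trivial on $B$, and each of them gives a term of modulus at most one. Proposition~\ref{p.upper}(a) bounds the other terms. This proves the upper bound in (ii).

For the lower bound, consider the game over $G/B$ with target $t+B$. Its subgroup $B(\cdot)$ is trivial, so it has a perfect commuting-operator strategy. The players use an independent copy of this strategy in each of the $n$ coordinates. Each player adds up his $n$ answers and lifts the sum to $G$, and player $1$ adds a uniformly random element of $B$. The difference between the total and the target is then uniform on $B$, so they win with probability $1/|B|$.
\end{proof}

\section{Proof of Theorem~\ref{t.conn}: from free groups to finite groups}\label{s.conn}

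The first step is the standard commutator argument for subgroups of a product that project onto every pair of factors; see \cite{bhms}. The second step uses a theorem of Mal'cev \cite{malcev}: every subgroup of a finitely generated nilpotent group is an intersection of subgroups of finite index. We write $\gamma_k$ for the $k$-th term of the lower central series.

\begin{proof}[Proof of Theorem~\ref{t.conn}]
Assume that $B=\{0\}$, and let $H$ and $\sigma$ be as in Proposition~\ref{p.free}. Fix $i\neq j$. Two elements of $E$ that share their $i$-th or their $j$-th question have the same image in $\Gamma/N_iN_j$. By pairwise connectivity, every $e\in E$ has the same image as $e_0$, which is the identity. Therefore $N_iN_j=\Gamma$, and so $\phi_i(N_j)=\Gamma_i$.

Now fix $i$, list the other players as $j_1,\ldots,j_{k-1}$, and take any $y_1,\ldots,y_k\in\Gamma_i$. Choose $w_1,\ldots,w_k\in\Gamma$ with $\phi_i(w_r)=y_r$ for all $r$ and $w_r\in N_{j_r}$ for $r<k$. The commutator
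\[
w=[\ldots[[w_1,w_2],w_3],\ldots,w_k]
\]
belongs to each of the normal subgroups $N_{j_r}$, and $\tilde t(w)=0$ because $G$ is abelian. Its image in $H$ has the commutator of $y_1,\ldots,y_k$ in position $i$ and the identity elsewhere. Such commutators generate $\gamma_k(\Gamma_i)$. Hence the subgroup $Z=\prod_i\gamma_k(\Gamma_i)$ is contained in $\ker\sigma$.

Put $\Lambda_i=\Gamma_i/\gamma_k(\Gamma_i)$. The group $\Lambda=\prod_i\Lambda_i$ is finitely generated and nilpotent, and it contains $H_1=H/Z$. The map $\sigma$ descends to $H_1$, and its kernel $H_0$ has finite index in $H_1$.

Choose a representative of each nontrivial coset of $H_0$ in $H_1$. By Mal'cev's theorem, each representative lies outside some finite-index subgroup of $\Lambda$ that contains $H_0$. The intersection $M$ of these finitely many subgroups has finite index in $\Lambda$ and satisfies $M\cap H_1=H_0$.

Let $M_i$ be a normal subgroup of finite index in $\Lambda_i$ that is contained in $M\cap\Lambda_i$. Then $\prod_iM_i\subset M$, so $\sigma$ vanishes on $H_1\cap\prod_iM_i$. Thus $\sigma$ descends to the image of $H_1$ in $\prod_i\Lambda_i/M_i$. This is a finite group model, and Proposition~\ref{p.model} gives a perfect finite-dimensional strategy.

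Finally, if $\omega^*(\cG)<1$, then $B\neq\{0\}$ by what we have just shown, and Theorem~\ref{t.main} applies.
\end{proof}

\section{Conclusions and final comments}\label{s.final}

Theorem~\ref{t.main} settles the exponential parallel repetition problem for linear games in the commuting-operator model, for any number of players and any distribution of the questions.

In the finite-dimensional model it gives exponential decay for every linear game, with the possible exception of games that satisfy $\omega^*(\cG)<1=\wco(\cG)$. There are no such three-player XOR games, by \cite{wh}, and no such games with pairwise connected questions, by Theorem~\ref{t.conn}. We have not excluded them in general. By Proposition~\ref{p.model}, it would suffice to show that every game with $B=\{0\}$ has a finite group model.

The rate in Theorem~\ref{t.system} is weak, since our bound on the number of doublings is exponential in the length of the refutation. Also, Corollary~\ref{c.comm} only treats winning fractions close to one. We do not know whether winning a fraction $\wco(\cG)+\delta$ of the copies is exponentially unlikely for every $\delta>0$.

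\end{document}
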